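\documentclass[11pt,reqno]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Td}{{\mathbb T_d}}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\Cmax}{\mathcal C_{\max}}
\newcommand{\Csec}{\mathcal C_{\mathrm{sec}}}

\begin{document}

\title{\bf\large LEVEL-SET PERCOLATION ON EXPANDERS:\\ GIANT COMPONENTS OF ALL LOCAL MODELS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an arbitrary percolation model on locally tree-like regular
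expanders that can be sampled locally from independent labels. We prove that
each indistinguishability class of clusters with infinitely many ends in the
limiting model on the tree gives rise to one giant component, which is
essentially an expander. No monotonicity, Markov property, correlation
inequality or finite energy is assumed. In particular, every such model with
average degree larger than two has a giant component. By the same method we
show that, at every level, the largest component of the level set of the
zero-average Gaussian free field on \emph{any} locally convergent sequence of
bounded-degree expanders has the density predicted by the local limit, that
all other components are sublinear, and that the phase transition is
continuous. On tree-like regular expanders this holds for all Gaussian fields
defined by a spectral multiplier, including band-limited random waves.
\end{abstract}

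\section{Introduction}

This article asks when the giant components of a dependent percolation model
on a large expander can be read off from the infinite clusters of its local
limit. For regular, locally tree-like expanders we answer the question for all
models that can be sampled locally. Our main examples are level sets of
Gaussian fields.

The question has so far been treated one model at a time. For Bernoulli
percolation it is the subject of \cite{ABS04,BNP,KLS,ABS23}, and for the vacant
set of random walk of \cite{CTW}. For the Gaussian free field, the critical
level on the $d$-regular tree $\Td$ was characterised in \cite{Szn}.
Ab\"acherli and \v Cern\'y analysed the off-critical clusters on $\Td$ in
\cite{AC1}, and used this in \cite{AC2} to exhibit a phase transition at the
same level on tree-like regular expanders. The giant component was then found
in \cite{CK} for random regular graphs and in \cite{Cer} for the graphs of
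\cite{AC2}. Continuity of the transition on $\Td$ was proved in \cite{CL}.
Finite graphs that are not tree-like have been studied for the metric-graph
variant of the model, see \cite{GP1,GP2}. In a different direction, Elon and
Smilansky \cite{Elo,ES} predicted a transition for the level sets of
eigenvectors, governed by Gaussian waves on $\Td$.

The existing proofs merge large clusters by an independent perturbation that
can only open vertices or edges (sprinkling), or rely on exact formulas and
branching descriptions. Many natural models offer neither. For instance, on
$\Td$ the value of a band-limited random wave at one vertex is determined by
its other values.

Let us describe the setting. Fix $d\ge3$. Throughout, $G_n=(V_n,E_n)$ are
connected simple graphs with degrees at most $d$ and $|V_n|=n$, where $n$ tends
to infinity along some sequence. With $L_n$ the graph Laplacian, we always
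assume:
\begin{itemize}
\item[(A1)] $G_n$ converges locally to a random rooted graph $(G,o)$;
\item[(A2)] the second smallest eigenvalue of $L_n$ is at least $\gamma>0$.
\end{itemize}
Some of the results need in addition:
\begin{itemize}
\item[(T1)] $G_n$ is $d$-regular and $G=\Td$;
\item[(T2)] the largest eigenvalue of $L_n$ is at most $2d-\gamma$.
\end{itemize}
Random regular graphs satisfy all four conditions, and so do non-bipartite
Ramanujan graphs of growing girth.

We call a random subgraph $\omega_n$ of $G_n$ \emph{local} if, up to an
arbitrarily small fraction of the edges, it is the output of a rule of bounded
radius applied to i.i.d.\ labels on the vertices. Its limit $\omega$ is a factor
of i.i.d.\ on $G$; precise definitions are in Section~\ref{s:not}. We write
$\Cmax$ and $\Csec$ for the largest and second largest components of
$\omega_n$.

On $\Td$, a theorem of Chifan and Ioana \cite{CI} divides the clusters of
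$\omega$ with infinitely many ends into countably many classes, within which
they are indistinguishable. Our first result (Theorem~\ref{t:tree}) states that
under (T1) and (T2), for \emph{every} local model,
\begin{equation}\label{e:i1}
\parbox{12cm}{all but $o(n)$ of the vertices of $G_n$ corresponding to a given
class lie in one component of $\omega_n$, and all but $\varepsilon n$ of them
span an expander in $\omega_n$.}
\end{equation}
If the infinite clusters form a single such class, it follows that
\begin{equation}\label{e:i2}
\frac{|\Cmax|}n\to\Prob[\text{the cluster of $o$ is infinite}],
\qquad \frac{|\Csec|}n\to0\qquad\text{in probability.}
\end{equation}
Another consequence (Corollary~\ref{c:two}) is a finite-graph version of
H\"aggstr\"om's threshold \cite{Hag} for invariant percolation on trees:
\begin{equation}\label{e:i3}
\parbox{12cm}{every local model in which an edge is open with limiting
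probability larger than $2/d$ has a giant component.}
\end{equation}

We then turn to the Gaussian fields $f_n=\phi(L_n)W$, where $W$ is a standard
Gaussian vector, and to their level sets $\{f_n\ge h\}$. The choice
$\phi(\lambda)=\lambda^{-1/2}\one_{\lambda>0}$ gives the zero-average Gaussian
free field, up to the normalisation of \cite{AC2}. The indicator of an interval
gives a random combination of the eigenvectors in a spectral window. Let
$\eta(h)$ be the percolation probability of the limiting field. We prove in
Theorem~\ref{t:gauss} that
\begin{equation}\label{e:i4}
\parbox{12cm}{\eqref{e:i2} holds at every level $h\in\R$, and $\eta$ is
continuous on $\R$,}
\end{equation}
in two cases: for the free field on \emph{arbitrary} graphs satisfying (A1) and
(A2), and for essentially \emph{arbitrary} $\phi$ under (T1). For the free field
under the assumptions of \cite{AC2}, this recovers the laws of large numbers of
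\cite{CK,Cer} and the continuity proved in \cite{CL}.

The proof replaces sprinkling by a rigidity argument. Suppose that a class can
be split in two on $G_n$ by cutting $o(n)$ open edges. The indicator of one part
is then nearly contained in the bottom eigenspace of a Laplacian of the open
graph. This space has dimension $o(n)$, because the limiting clusters are
nonamenable. Resampling a small fraction of the labels hardly moves it, and a
union bound shows that the splitting survives the resampling. After finitely
many steps all labels have been replaced. We arrive at a splitting of the
clusters of a fresh configuration by means of data that are independent of it.
On the tree this contradicts the Howe--Moore property, and for Gaussian fields
it is excluded by a surgery on the labels.

The idea of carrying an invariant object along a deformation controlled by a
spectral gap is taken from Popa's deformation/rigidity theory \cite{Pop}, as
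used in \cite{CI}. The union bound descends from the sprinkling argument of
\cite{AKS}, and the use of frequencies along a random walk from \cite{LS}. The
step that connects these ideas to finite graphs is Lemma~\ref{l:swap}.

The article is organised as follows. Section~\ref{s:not} contains the notation
and the facts about invariant percolation that we use. In Section~\ref{s:rig} we
prove a general criterion for a family of infinite clusters to produce a single
giant component. We verify it for all local models on the tree in
Section~\ref{s:tree}, and for Gaussian level sets in Section~\ref{s:gauss}.

\section{Notation and useful results}\label{s:not}

\subsection{Factors and limit processes}

A \emph{process} is a unimodular random rooted graph with marks on its vertices;
see \cite{AL} for background. Thus the mass transport principle
$\E\sum_xF(o,x)=\E\sum_xF(x,o)$ holds. A \emph{vertex function} $g$ is a
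measurable function of the isomorphism class of the rooted marked graph, and
$g(x)$ is its value when the root is moved to $x$. We write $L^2$ for the Hilbert
space of vertex functions with norm $\|g\|^2=\E[g(o)^2]$. A vertex function $Z$ is
\emph{invariant} if almost surely $Z(x)=Z(o)$ for all $x$. It is \emph{local} if
it depends only on a ball of fixed radius, in which case it can also be evaluated
on $G_n$. Bounded, uniformly continuous local functions are dense in $L^2$.

By \emph{labels} we mean i.i.d.\ marks independent of the graph. The letter $W$
denotes standard Gaussian labels, from which any other labels can be generated. A
\emph{factor} is a vertex function of the labels, or a set of vertices or edges
determined by them in the same equivariant way. Every factor is a limit in
probability of local ones.

Random sets $A_n\subseteq V_n$, defined on a space carrying labels $W$ on $G_n$,
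\emph{approximate} the factor $A$ if for each $\varepsilon>0$ there is a local
factor $A'$ with
\begin{equation}\label{e:approx}
\Prob[o\in A\triangle A']\le\varepsilon
\quad\text{and}\quad
\limsup_n\tfrac1n\E|A_n\triangle A'(G_n,W)|\le\varepsilon .
\end{equation}
Such sets exist by a diagonal argument, they are unique up to $o(n)$ vertices,
and $|A_n|/n\to\Prob[o\in A]$ in probability. For sets of edges the definition is
the same, with the first event read as `$o$ is an endpoint of an edge in the
symmetric difference'. A \emph{local model} is a sequence
$\omega_n\subseteq E_n$ that approximates a factor $\omega$. Site percolation is
included by opening the edges between open vertices.

Let $X$ be labels on $G_n$ and let $\chi_n:V_n\to[0,1]$ be \emph{arbitrary}
random functions on the same probability space. A subsequential limit in law of
$(G_n,X,\chi_n)$, rooted at a uniform vertex, is called a \emph{limit process}.
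The labels have the same law for every $n$. Hence, by Lusin's theorem, the
convergence holds jointly with all local factors, and so with all sequences that
approximate a factor. Adding independent labels to a limit process gives a limit
process.

\begin{lemma}\label{l:inv}
Let $Z$ be a bounded vertex function of a limit process. Let $z$ be a bounded,
uniformly continuous local function with $\|Z-z\|\le\delta$. Denote by $z_n$ its
evaluation on $G_n$ and by $\bar z_n$ the average of $z_n$ over $V_n$.

\textup{(i)} If $Z$ is invariant, then
$\limsup_n\frac1n\E\sum_x(z_n(x)-\bar z_n)^2\le c\delta^2$.

\textup{(ii)} If $Z$ is invariant, then $\E[aZ]=\E[a]\,\E[Z]$ for every bounded
factor $a$. In particular, invariant factors are constant.

\textup{(iii)} Assume \textup{(T1)} and \textup{(T2)}. If $Z(x)=Z(y)$ whenever
$x$ and $y$ are at distance two, then $Z$ is invariant.
\end{lemma}

\begin{proof}
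By (A2), the quantity in (i) is at most
$(2\gamma)^{-1}\E\sum_{y\sim o}(z(o)-z(y))^2$, which is at most
$2d\delta^2/\gamma$ by mass transport. For (ii) we may take $a$ local. Its
average over $V_n$ then has variance $O(1/n)$. Together with (i) this gives
$\E[az]=\E[a]\,\E[z]+O(\delta)$, and we let $\delta\to0$. In (iii) the two-step
random walk on $G_n$ has a uniform spectral gap, so the bound in (i) holds again.
Hence $\E\sum_{y\sim o}(z(o)-z(y))^2\le c\delta^2$, and we let $\delta\to0$.
\end{proof}

\subsection{Clusters}

Fix a factor $\omega$ of $W$, whose edges we call open. The \emph{cluster walk}
$(Y_k)_{k\ge0}$ crosses each open edge at its current position with probability
$1/d$, and otherwise stays put. In any process containing $W$, its transition
operator is a self-adjoint contraction of $L^2$. The fixed vectors are the
\emph{cluster functions}, that is, those constant on every cluster. Let $\cE$ be
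the orthogonal projection onto them. By the ergodic theorem, $\cE g$ is the limit
of the Ces\`aro averages of the transition operator applied to $g$. For bounded
$g$ and any starting point $x$, almost surely
\begin{equation}\label{e:freq}
\lim_{k\to\infty}\frac1k\sum_{j<k}g(Y_j)=\cE g(x).
\end{equation}

A \emph{cluster set} is a factor $A$ of $W$ that is a union of clusters. It is
\emph{hyperfinite} if its clusters can be cut into finite pieces by removing a
factor set of edges that touches $o$ with arbitrarily small probability. It is
\emph{nonamenable} if it contains no hyperfinite cluster set of positive
probability. We need two known facts. The first one (see \cite{Ada}, \cite{LS}
and \cite{AL}, Sections 6 and 8) is that
\begin{equation}\label{e:ends}
\parbox{12cm}{almost surely, a cluster with at least three ends has no isolated
end, and the union of these clusters is nonamenable.}
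\end{equation}
The second one (see \cite{BLS,Kai}) is that
\begin{equation}\label{e:core}
\parbox{12cm}{if $A$ is not hyperfinite, there are $\iota>0$ and a factor
$B\subseteq A$ with $\Prob[o\in B]>0$ such that every finite $S\subseteq B$ is
joined to $B\setminus S$ by at least $\iota|S|$ open edges.}
\end{equation}
(To obtain $B$, one repeatedly removes finite sets that violate the inequality.
If nothing remains for any $\iota$, mass transport shows that $A$ is hyperfinite.)
A cluster meeting such a set $B$ is transient. Hence all clusters of a
nonamenable cluster set are transient.

We call a finite graph a \emph{$\kappa$-expander} if every set $S$ of at most half
of its vertices has at least $\kappa|S|$ boundary edges. Constants $c,c'$ are
positive, may change from line to line, and depend only on $d$ and $\gamma$
unless a subscript indicates otherwise.

\section{Rigidity of cluster functions}\label{s:rig}

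In this section only (A1) and (A2) are assumed. We say that a cluster set $A$ is
\emph{indistinguishable with scenery} if the following holds:
\begin{equation}\label{e:IS}
\parbox{12cm}{in every limit process $(G,o,W,\xi)$ in which the remaining marks
$\xi$ are independent of $W$ given $(G,o)$, every cluster function agrees on $A$
with an invariant function.}
\end{equation}

\begin{theorem}\label{t:crit}
Let $\omega_n$ approximate $\omega$. Let $A$ be a nonamenable cluster set with
$\Prob[o\in A]>0$ that satisfies \eqref{e:IS}, and let $A_n$ approximate $A$. For
every $\varepsilon>0$ there is $\kappa>0$ such that, with probability tending to
one, $\omega_n$ induces a $\kappa$-expander on some $H\subseteq A_n$ with
$|A_n\setminus H|\le\varepsilon n$. If $A$ is the union of all infinite clusters,
then \eqref{e:i2} holds.
\end{theorem}

A splitting of $A_n$ depends on the labels in an uncontrolled way, so
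\eqref{e:IS} does not apply to it. The following proposition removes the
independence assumption.

\begin{proposition}\label{p:rig}
Let $A$ be as in Theorem~\ref{t:crit}. In every limit process $(G,o,W,\chi)$,
every cluster function agrees on $A$ with an invariant function.
\end{proposition}

We prove the proposition through two lemmas. Take $B$ and $\iota$ from
\eqref{e:core}, and let $L_B$ be the Laplacian of the graph of open edges within
$B$. Define the matrix
\[
P=I-\frac{L_B}{2d}\quad\text{on }B\times B,\qquad P=0\quad\text{elsewhere}.
\]
It is symmetric, with non-negative entries and row sums at most one. It acts both
on $L^2$ and on $\ell^2(G)$, and the difference between the two actions drives the
proof. On $L^2$ we have $0\le P\le1$, and $P$ fixes $\one_B\,g$ for every cluster
function $g$. On $\ell^2(G)$, Cheeger's inequality gives
$0\le P\le\rho:=1-\iota^2/(4d^2)$. With
\[
q(u)=\max\Big\{0,\frac{u-\rho}{1-\rho}\Big\},\qquad u\in[0,1],
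\]
the spectral theorem therefore yields
\begin{equation}\label{e:q}
q(P)=0\ \text{ on }\ell^2(G),\qquad
\|g-q(P)g\|\le\frac{\|g-Pg\|}{1-\rho}\ \text{ for }g\in L^2 .
\end{equation}

Add to the limit process three independent families of labels: $U$, uniform on
$[0,1]$, and $W',W^\flat$, standard Gaussian. Write $X=(W,W',W^\flat,U)$. From now
on $L^2$ refers to the enlarged process. For $s\in[0,1]$ set
\[
W^s_x=W'_x\ \text{ if }U_x\le s,\qquad W^s_x=W_x\ \text{ otherwise}.
\]
Each $W^s$ is a family of standard Gaussian labels, with $W^0=W$ and $W^1=W'$. We
denote by $A_s,B_s,P_s,\cE_s$ the objects built from $W^s$.

The labels $X$ consist of $W^s$ and of labels independent of it. Hence
\eqref{e:IS} and Lemma~\ref{l:inv}(ii) give
\begin{equation}\label{e:erg}
\cE_s(a\one_{A_s})=\E[a\mid o\in A_s]\,\one_{A_s}
\qquad\text{for every bounded factor $a$ of $X$.}
\end{equation}
In particular $\cE_s\one_{B_s}=\beta\one_{A_s}$, where
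$\beta=\Prob[o\in B\mid o\in A]$. Let $F_s\subseteq L^2$ be the space of products of
$\one_{B_s}$ with a cluster function for $W^s$. The orthogonal projection onto
$F_s$ is then
\begin{equation}\label{e:Pi}
\Pi_sg=\beta^{-1}\one_{B_s}\,\cE_s(\one_{B_s}g).
\end{equation}

Fix $0\le s<s'\le1$ and put $M=\{x:s<U_x\le s'\}$. Let $\tau X$ be obtained from
$X$ by exchanging $W_x$ and $W'_x$ for all $x\in M$. This exchanges $W^s$ and
$W^{s'}$. Let $W^*$ be equal to $W^\flat$ on $M$ and to $W^s$ elsewhere. It is
unchanged by $\tau$. Write $P_*$ for the matrix built from $W^*$.

The first lemma says that applying $q(P_*)$ erases all local information that
could tell $W^s$ from $W^{s'}$. It is the only step of the proof of
Proposition~\ref{p:rig} that uses counting on the finite graphs.

\begin{lemma}\label{l:swap}
Let $g\in L^2$ and $\tilde g=q(P_*)g$. Then $(G,o,\tau X,\tilde g)$ and
$(G,o,X,\tilde g)$ have the same law.
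\end{lemma}

\begin{proof}
As $q(P_*)$ is a contraction of $L^2$, we may assume that $g$ is local and
uniformly continuous, with $|g|\le1$. Let $g_n$ be its evaluation on $G_n$. Fix a
local Lipschitz function $\psi(X,u)$ of the labels and of one further real mark
$u$, with $|\psi|\le1$. Fix also a small $\delta>0$.

Replace $B$ and $\omega$ in the definition of $P_*$ by local approximations. This
gives a matrix $P'$ that is a local function of $W^*$, makes sense on $G_n$ as
well, and satisfies $0\le P'\le1$. As the approximations improve,
\[
p(P')g\to p(P_*)g\ \text{ in }L^2,\qquad \E[p(P')(o,o)]\to\E[p(P_*)(o,o)].
\]
This holds for polynomials $p$, and hence for all continuous $p$ by the
Weierstrass theorem. By \eqref{e:q} we can thus arrange that
\[
\|q(P')g-\tilde g\|\le\delta,\qquad \E[q(P')^2(o,o)]<\delta^5 .
\]
Let $Q_n$ be the matrix $q(P')$ on $G_n$. Polynomial approximation also shows that
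$(G_n,X,Q_ng_n)$ converges to $(G,o,X,q(P')g)$, and that
$\E\operatorname{Tr}Q_n^2\le\delta^5n$ for large $n$.

With probability at least $1-\delta$ we have
$\operatorname{Tr}Q_n^2\le\delta^4n$. This event depends only on $W^*$. On it, at
most $\delta^2n$ eigenvalues of $Q_n$ exceed $\delta$, and none exceeds one.
Consequently there is a set $\mathcal N\subseteq\R^{V_n}$, determined by $W^*$, with
\[
|\mathcal N|\le(3/\delta)^{\delta^2n},
\]
such that $Q_nv$ is within Euclidean distance $2\delta\sqrt n$ of $\mathcal N$
whenever $|v|\le\sqrt n$. This applies to $v=g_n$, however $g_n$ depends on the
labels.

For $u\in\R^{V_n}$ define
\[
\Delta(u)=\frac1n\sum_{x\in V_n}\big(\psi(X,u)(x)-\psi(\tau X,u)(x)\big).
\]
Given $W^*$, the labels $X_x$ are independent and their joint law is preserved by
$\tau$. So for fixed $u$ the variable $\Delta(u)$ has conditional mean zero.
Changing one label changes it by at most $c_\psi/n$. The bounded differences
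inequality gives
\[
\Prob\big[|\Delta(u)|>\sqrt\delta\ \big|\ W^*\big]\le2e^{-c'_\psi\delta n}.
\]
For small $\delta$ we have $\delta^2\log(3/\delta)<c'_\psi\delta$, and we can take a
union bound over $\mathcal N$. Since
$|\Delta(u)-\Delta(u')|\le c_\psi|u-u'|/\sqrt n$, it follows that
$\limsup_n\E|\Delta(Q_ng_n)|\le c_\psi\sqrt\delta$. Passing to the limit,
\[
\big|\E\,\psi(X,\tilde g)-\E\,\psi(\tau X,\tilde g)\big|\le c_\psi\sqrt\delta .
\]
As $\delta$ and $\psi$ are arbitrary, the lemma follows.
\end{proof}

The second lemma shows that the spaces $F_s$ move slowly. Its point is that the
error is relative to $\|g\|$, uniformly in $g$, so that it can be iterated.

\begin{lemma}\label{l:step}
There is $t>0$ such that $\|g-\Pi_{s'}g\|\le\frac12\|g\|$ whenever $0<s'-s\le t$
and $g\in F_s$.
\end{lemma}

\begin{proof}
Let $D(x,y)=|P_s(x,y)-P_*(x,y)|$ and $e(x)=\sum_yD(x,y)\le2$. Since $P_sg=g$, the
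Cauchy--Schwarz inequality and mass transport give
\[
\|g-P_*g\|^2\le2\,\E\sum_yD(o,y)g(y)^2=2\,\E[g(o)^2e(o)].
\]
Write $g=\one_{B_s}\hat g$ with $\hat g$ a cluster function. Then $\hat g^2$ is
constant on clusters, and $e$ is a bounded factor of $X$. Applying \eqref{e:erg}
to $e\one_{B_s}$ and to $\one_{B_s}$, we obtain
\[
\E[g(o)^2e(o)]=\E[e(o)\mid o\in B_s]\;\|g\|^2 .
\]
Now $W^*$ arises from $W^s$ by resampling each label with probability $s'-s$. As
$B$ and $\omega$ are limits of local factors, $\E[e(o)]$ tends to zero with
$s'-s$, uniformly in $s$. By \eqref{e:q} we can therefore choose $t$ so that
$\tilde g=q(P_*)g$ satisfies $\|g-\tilde g\|\le\frac14\|g\|$.

By \eqref{e:Pi}, the number $\|\tilde g-\Pi_s\tilde g\|$ depends only on the law of
$(G,o,W^s,\tilde g)$. Lemma~\ref{l:swap} thus yields
\[
\|\tilde g-\Pi_{s'}\tilde g\|=\|\tilde g-\Pi_s\tilde g\|\le\|\tilde g-g\|,
\]
where the inequality holds because $g\in F_s$. Hence
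$\|g-\Pi_{s'}g\|\le\|g-\Pi_{s'}\tilde g\|\le2\|g-\tilde g\|\le\frac12\|g\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rig}]
Let $\mathcal Z\subseteq L^2$ be the space of invariant functions. By
Lemma~\ref{l:inv}(ii), $\|Z\one_{B_s}\|^2=\Prob[o\in B]\,\|Z\|^2$ for invariant $Z$.
So $\one_{B_s}\mathcal Z$ is a closed subspace of $F_s$. Its orthogonal complement
in $F_s$ is
\[
F_s^\circ=\{g\in F_s:\ \E[gZ]=0\text{ for all }Z\in\mathcal Z\}.
\]
We claim that $\Pi_{s'}F_s^\circ\subseteq F_{s'}^\circ$. Multiplication by a bounded
$Z\in\mathcal Z$ commutes with the projections \eqref{e:Pi}. Moreover
$\Pi_{s'}1=\one_{B_{s'}}$, and by \eqref{e:erg} the function $\Pi_s\one_{B_{s'}}$
equals $b\one_{B_s}$ for a constant $b$. For $g\in F_s^\circ$ we therefore have
\[
\E[(\Pi_{s'}g)Z]=\E[gZ\one_{B_{s'}}]=\E[gZ\,\Pi_s\one_{B_{s'}}]=b\,\E[gZ]=0,
\]
which proves the claim.

Take $g_0\in F_0^\circ$ and an integer $K\ge1/t$, and define
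$g_k=\Pi_{k/K}\,g_{k-1}$ for $1\le k\le K$. Then $g_K\in F_1^\circ$, and
$\|g_K\|\ge2^{-K}\|g_0\|$ by Lemma~\ref{l:step}. But $W^1=W'$ is independent of all
the other marks $(\chi,W,W^\flat,U)$ given $(G,o)$. So \eqref{e:IS} shows that
$F_1=\one_{B_1}\mathcal Z$. Hence $g_K=0$, and thus $g_0=0$.

We have proved that $F_0=\one_B\mathcal Z$. In other words, every cluster function
agrees on $B$ with an invariant function. Since $\cE\one_B=\beta\one_A$, every
cluster in $A$ meets $B$, and the two functions agree on $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
We may assume that $\varepsilon<\frac14\Prob[o\in A]$. For $S\subseteq V_n$ let
$\partial S$ be the set of edges of $\omega_n$ with exactly one endpoint in $S$, and
put
\[
m_n=\min_{S\subseteq V_n}\Big\{|\partial S|+(\varepsilon n-|A_n\cap S|)_+
+(\varepsilon n-|A_n\setminus S|)_+\Big\}.
\]
We first show that $\liminf_n\E[m_n]/n>0$. Otherwise, take minimisers $S_n$ along a
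subsequence on which $\E[m_n]=o(n)$, and a limit process of $\chi_n=\one_{S_n}$. The
limit $\chi$ is a cluster function, because $\E|\partial S_n|=o(n)$. By
Proposition~\ref{p:rig} it agrees on $A$ with an invariant function
$Z\in\{0,1\}$. With $z$ and $\delta$ as in Lemma~\ref{l:inv}(i), we get
\[
\limsup_n\frac1n\,\E\sum_{x\in A_n}(\chi_n(x)-\bar z_n)^2\le c\delta^2 .
\]
Whatever the value of $\bar z_n$, the sum is at least
$\frac14\min\{|A_n\cap S_n|,|A_n\setminus S_n|\}\ge\frac14(\varepsilon n-m_n)$. For
small $\delta$ this is a contradiction.

Changing one edge of $\omega_n$ or one vertex of $A_n$ changes $m_n$ by at most one.
If $\omega_n$ and $A_n$ are replaced by local factors, $m_n$ has variance $O(n)$ by
the Efron--Stein inequality. In view of \eqref{e:approx}, $(m_n-\E[m_n])/n\to0$ in
probability. Thus there is $\kappa>0$ such that $m_n>2\kappa n$ with probability
tending to one. Since $A$ is a union of clusters, also $|\partial A_n|\le\kappa n$
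with probability tending to one, and likewise $|A_n|\ge4\varepsilon n$. We work on
these three events.

Start with $H=A_n$. As long as the open graph on $H$ is not a $\kappa$-expander,
remove from $H$ a set that witnesses this. At all times $R=A_n\setminus H$ satisfies
$|\partial R|\le\kappa|R|+|\partial A_n|\le2\kappa n$. Suppose that $|R|$ reaches
$\varepsilon n$. At the first such time $|R|\le\varepsilon n+|A_n|/2$, so that
$|A_n\setminus R|\ge\varepsilon n$. This contradicts $m_n>2\kappa n$. Hence the
procedure stops with $|R|<\varepsilon n$, which proves the first assertion.

In particular $|\Cmax|\ge(\Prob[o\in A]-o(1))n$. On the other hand, for any local
model and fixed $k$, the fraction of vertices in components of size at least $k$
converges in probability to the probability $\eta_k$ that the cluster of $o$ has at
least $k$ vertices. Therefore
\begin{equation}\label{e:upper}
|\Cmax|+|\Csec|\le2k+(\eta_k+o(1))n .
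\end{equation}
Letting $k\to\infty$ gives \eqref{e:i2} when $A$ is the union of all infinite
clusters.
\end{proof}

\section{Local models on regular tree-like expanders}\label{s:tree}

We now take $G=\Td$ and an arbitrary factor $\omega$. A \emph{class} is a cluster
set of positive probability, consisting of clusters with infinitely many ends,
that contains no cluster set of smaller positive probability.

Chifan and Ioana \cite{CI} proved the following. For any subrelation of the orbit
relation of a Bernoulli shift of a countable group, the space splits into one
invariant piece on which the subrelation is hyperfinite and countably many on which
it is ergodic. We apply this to the cluster relation, viewing $\Td$ as a Cayley
graph of the free product of $d$ copies of $\mathbb Z/2\mathbb Z$. Together with
\eqref{e:ends}, it shows that almost surely the clusters with infinitely many ends
are partitioned into countably many classes.

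\begin{theorem}\label{t:tree}
Assume \textup{(A1)}, \textup{(A2)}, \textup{(T1)} and \textup{(T2)}. Let
$\omega_n$ be any local model and $A$ any class of its limit $\omega$. Then the
conclusions of Theorem~\ref{t:crit} hold for $A$. In particular, one component of
$\omega_n$ contains all but $o(n)$ vertices of $A_n$.
\end{theorem}

Only $o(n)$ open edges leave $A_n$. So, up to the removal of $o(n)$ edges, different
classes give different giant components, and their densities are the numbers
$\Prob[o\in A]$.

\begin{proof}
The class $A$ is nonamenable by \eqref{e:ends}, so we only have to verify
\eqref{e:IS}. We regard $W$ and $\xi$ as independent random markings of $\Td$ whose
laws are invariant under $\Gamma=\operatorname{Aut}(\Td)$. Let $\mathcal H$ be the
space of all square-integrable functions of $\xi$, and $\pi$ the natural unitary
representation of $\Gamma$ on it.

Let $\Gamma^+$ be the subgroup of index two that preserves the bipartition of $\Td$,
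and let $\mathcal H^+$ be the space of its fixed vectors. The group $\Gamma^+$ has the
Howe--Moore property \cite{LM}: in a continuous unitary representation without
non-zero fixed vectors, all matrix coefficients vanish at infinity. Therefore
\begin{equation}\label{e:HM}
\langle v,\pi(\alpha)v'\rangle\to0\quad\text{as }\alpha\to\infty\text{ in }\Gamma,
\end{equation}
uniformly for $v,v'$ in compact subsets of $(\mathcal H^+)^\perp$. The elements of
$\mathcal H^+$ are vertex functions that agree at vertices at distance two. By
Lemma~\ref{l:inv}(iii), applied to truncations, they are fixed by all of $\Gamma$.

Let $g\in L^2$ be a cluster function; we may assume that it vanishes off $A$. Define
$\Psi(W)\in\mathcal H$ as the function $\xi\mapsto g(o)$. If $x$ is in the cluster of
$o$ and $\alpha x=o$, then $g(x)=g(o)$ reads
\begin{equation}\label{e:cocycle}
\Psi(W)=\pi(\alpha^{-1})\Psi(\alpha W).
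\end{equation}
The same identity holds for the component $\Psi^\perp$ of $\Psi$ orthogonal to
$\mathcal H^+$.

Run the cluster walk from $o$ and choose $\alpha_k$ uniformly among the automorphisms
that map $Y_k$ to $o$. By stationarity $\alpha_kW$ has the law of $W$. Thus the laws
of $\Psi^\perp(W)$ and $\Psi^\perp(\alpha_kW)$ coincide, and are tight in
$\mathcal H$. On $\{o\in A\}$ the cluster is infinite, so $\alpha_k\to\infty$ in
probability. By \eqref{e:cocycle} and \eqref{e:HM},
\[
\|\Psi^\perp(W)\|^2_{\mathcal H}
=\big\langle\Psi^\perp(W),\pi(\alpha_k^{-1})\Psi^\perp(\alpha_kW)\big\rangle\to0
\quad\text{in probability}.
\]
Hence $\Psi(W)\in\mathcal H^+$ almost surely, and \eqref{e:cocycle} becomes
$\Psi(W)=\Psi(\alpha W)$. Each coordinate of $\Psi$ in an orthonormal basis of
$\mathcal H^+$ is then a factor of $W$ that is constant on clusters. As $A$ is a
class, it is constant on $A$. So $g$ agrees on $A$ with a fixed element of
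$\mathcal H^+$, which is an invariant function.
\end{proof}

\begin{corollary}\label{c:two}
Under the assumptions of Theorem~\ref{t:tree} on $G_n$, let $\omega_n$ be a local
model whose limit contains a given edge with probability larger than $2/d$. Then
there is $\kappa>0$ such that, with probability tending to one, $\omega_n$ contains a
$\kappa$-expander on at least $\kappa n$ vertices.
\end{corollary}

\begin{proof}
If no cluster of an invariant percolation on $\Td$ has infinitely many ends, the
expected degree is at most two (see \cite{Hag}, or \cite{AL}, Theorem~6.2). So
$\omega$ has at least one class.
\end{proof}

\begin{remark}
Condition (T2) cannot be dropped from Theorem~\ref{t:tree}. Let $d\ge4$ and open the
edge $xy$ when $W_xW_y<0$. On $\Td$ this is supercritical Bernoulli percolation. If
$G_n$ is bipartite, with sides marked by $\pm1$, then the product of the side of $x$
and the sign of $W_x$ is constant on components. It splits every class in half.
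\end{remark}

\section{Level sets of Gaussian fields}\label{s:gauss}

Let $L$ be the Laplacian of $G$ and $\mu$ its expected spectral measure at $o$. This is
the weak limit of the eigenvalue distributions of $L_n$. By (A2) it is carried by
$[\gamma,2d]$, so that $L\ge\gamma$ on $\ell^2(G)$ almost surely. In particular $G$
has a positive isoperimetric constant.

For a bounded Borel function $\phi$ on $[0,2d]$ we consider the fields
$f_n=\phi(L_n)W$ and $f=\phi(L)W$, in the following two cases.
\begin{itemize}
\item[(a)] $\phi(\lambda)=\lambda^{-1/2}\one_{\lambda\ge\gamma/2}$. Then $f_n$ is the
zero-average Gaussian free field on $G_n$, and $f$ is the Gaussian free field on $G$,
with covariance $L^{-1}$.
\item[(b)] Condition (T1) holds, $\phi$ is continuous Lebesgue-almost everywhere, and
$\int\phi^2\,d\mu>0$. Here $\mu$ is the Kesten--McKay law, which has a density.
\end{itemize}
Let $\eta(h)$ be the probability that $o$ is in an infinite component of $\{f\ge h\}$,
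and $h_\star=\inf\{h:\eta(h)=0\}$.

\begin{theorem}\label{t:gauss}
Assume \textup{(A1)}, \textup{(A2)} and either \textup{(a)} or \textup{(b)}. For every
$h\in\R$, the components of $\{f_n\ge h\}$ satisfy
\[
\frac{|\Cmax|}n\to\eta(h),\qquad\frac{|\Csec|}n\to0\qquad\text{in probability}.
\]
The level $h_\star$ is finite and $\eta$ is continuous on $\R$; in particular
$\eta(h_\star)=0$. For $h<h_\star$ and $\varepsilon>0$ there is $\kappa>0$ such that,
with probability tending to one, $\Cmax$ contains a $\kappa$-expander on all but
$\varepsilon n$ of its vertices.
\end{theorem}

To apply Theorem~\ref{t:crit} we need a way to join clusters. Given the graph and any
independent marks, the laws of $W$ and $W+u$ are equivalent for every
$u\in\ell^2(G)$, by the Cameron--Martin theorem. Hence
\begin{equation}\label{e:CM}
\parbox{12cm}{an almost sure property of $W$ holds almost surely for $W+u$,
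simultaneously for all $u$ in a countable subset of $\ell^2(G)$.}
\end{equation}
The shift changes the field by $\phi(L)u$. In case (a), the choice
$u=L^{1/2}(k\one_S)$ with $k\in\mathbb N$ large opens a given finite set $S$ and leaves
the field unchanged elsewhere. In case (b), $\phi(L)u$ can in general not be finitely
supported. The next lemma provides a substitute.

A \emph{half-tree} is a component $H$ of $\Td$ with one edge $pr$ removed. We call
$r\in H$ its root and $p\notin H$ its parent.

\begin{lemma}\label{l:surgery}
Assume \textup{(b)}. Let $H_1,H_2,H_3$ be disjoint half-trees whose roots $r_i$ are at
distance at least three from their median $x_0$. Let $S$ be the union of the geodesics
from $x_0$ to the $r_i$, with the roots $r_i$ and the parents $p_i$ removed. For every
$a:S\to\R$ there is $u\in\ell^2(\Td)$ such that $\phi(L)u$ equals $a$ on $S$ and
vanishes on each $H_i\cup\{p_i\}$.
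\end{lemma}

\begin{proof}
Let $\sigma_\lambda(\cdot,y)$ be the solution of $L\sigma=\lambda\sigma$ that is radial
about $y$ and equals one at $y$. For bounded $\psi$,
\begin{equation}\label{e:sph}
\psi(L)\delta_y=\int\psi(\lambda)\,\sigma_\lambda(\cdot,y)\,\mu(d\lambda).
\end{equation}
If $y,y'$ are distinct neighbours of a vertex $z$, then
\begin{equation}\label{e:diff}
\sigma_\lambda(\cdot,y)-\sigma_\lambda(\cdot,y')
\end{equation}
vanishes outside the two branches at $z$ that contain $y$ and $y'$. At $y$ it equals
$\frac{d^2-(d-\lambda)^2}{d(d-1)}$, which is bounded away from zero on the support of
$\mu$.

Choose a subset $\Lambda$ of this support with $\mu(\Lambda)>0$ on which $|\phi|$ is
bounded away from zero. Write $\langle\cdot\rangle$ for the $\mu$-average over
$\Lambda$. Let $x_1,\dots,x_d$ be the neighbours of $x_0$, and set $a(x_j)=0$ if
$x_j\notin S$. Put $\Sigma=\sum_{j\ge1}a(x_j)$. As $\mu$ has no atoms, there is an
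affine function $m$ with $\langle m\rangle=a(x_0)$ and
$\langle(d-\lambda)m\rangle=\Sigma$.

For $\lambda\in\Lambda$ we build an eigenfunction $v_\lambda$. Start with
$m(\lambda)\sigma_\lambda(\cdot,x_0)$. By adding multiples of \eqref{e:diff} with
$z=x_0$, we can change the values at $x_1,\dots,x_d$ by any vector with sum zero. We
thereby arrange that
\[
v_\lambda(x_0)=m(\lambda),\qquad
v_\lambda(x_j)=a(x_j)+\tfrac1d\big((d-\lambda)m(\lambda)-\Sigma\big),\quad 1\le j\le d.
\]
Now proceed outwards along each of the three geodesics. When $y$ is the next vertex and
$z$ the previous one, $z$ has a neighbour $y'$ off the geodesic, since $d\ge3$. Add a
multiple of \eqref{e:diff} so that $v_\lambda(y)=a(y)$ if $y\in S$, and $v_\lambda(y)=0$
if $y\in\{p_i,r_i\}$. This affects neither the values already fixed nor the other two
geodesics.

The result has the form $v_\lambda=\sum_yw_\lambda(y)\sigma_\lambda(\cdot,y)$, where the
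coefficients are bounded and continuous in $\lambda$. The sum runs over a fixed finite
set that meets $H_i$ only in $r_i$. So on $H_i$ the function $v_\lambda$ depends only on
the distance to $r_i$. As it vanishes at $p_i$ and $r_i$, the eigenvalue equation forces
it to vanish on $H_i$. Moreover $\langle v_\lambda\rangle=a$ on $S$. Finally, set
\[
u=\sum_y\psi_y(L)\delta_y,\qquad
\psi_y(\lambda)=\frac{\one_\Lambda(\lambda)\,w_\lambda(y)}{\phi(\lambda)\,\mu(\Lambda)}.
\]
Then $\phi(L)u=\langle v_\lambda\rangle$ by \eqref{e:sph}.
\end{proof}

We use the lemma with $a$ a large positive integer constant. This opens $S$, and only
countably many shifts are involved.

\begin{lemma}\label{l:gaussIS}
Assume \textup{(a)} or \textup{(b)}, and let $\eta(h)>0$. The union $A$ of the infinite
clusters of $\{f\ge h\}$ is nonamenable and satisfies \eqref{e:IS}.
\end{lemma}

\begin{proof}
We begin with nonamenability in case (a). The number of infinite clusters is constant by
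Lemma~\ref{l:inv}(ii). It is one or infinite, since otherwise opening a finite set would
decrease it, contradicting \eqref{e:CM}. Suppose it is one. Then the cluster relation on
$A$ is the restriction to $A$ of the full connectivity relation of $G$, and
hyperfiniteness passes from such a restriction to the whole relation. But $G$ is not
hyperfinite, because it has a positive isoperimetric constant. So $A$ is not hyperfinite.
By Lemma~\ref{l:inv}(ii) it has no non-trivial cluster subsets, and hence it is
nonamenable.

Suppose there are infinitely many infinite clusters, and that one of them has at most two
ends. Join it to two others by opening a finite set. This creates a cluster with at least
three ends, one of which is isolated, contradicting \eqref{e:ends} and \eqref{e:CM}. So
all infinite clusters have at least three ends, and $A$ is nonamenable by \eqref{e:ends}.

In case (b), call a half-tree $H$ \emph{alive} if its parent and root are open and the
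open component of the root within $H$ is infinite. This has positive probability. Factors
at distant locations are asymptotically independent, so almost surely every half-tree
contains infinitely many disjoint alive ones. Suppose that an infinite cluster has at most
two ends. Then there is an alive half-tree $H_1$ in which the component of the root has
exactly one end. Take two further alive half-trees such that all three are disjoint.
Passing to smaller half-trees, we may assume that Lemma~\ref{l:surgery} applies. After the
shift, the three components belong to one cluster, and the end in $H_1$ is isolated. This
is the same contradiction as before.

We turn to \eqref{e:IS}. Let $\psi$ be a bounded, uniformly continuous local function of
$(W,\xi)$. The functions $\cE\psi$ are dense in the space of cluster functions. It thus
suffices to show that almost surely $\cE\psi$ takes the same value on all infinite
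clusters. Suppose that it takes different values $b_1,b_2$ on clusters
$\mathcal C_1,\mathcal C_2$. Both are transient, as $A$ is nonamenable.

In case (a), open a finite path $S$ joining the two clusters. Each $\mathcal C_i$ has a
vertex from which the walk avoids $S$ and its neighbours forever with positive
probability. In case (b), transience provides disjoint half-trees $H_1,H_2$, as far apart
as we wish, such that $p_i,r_i\in\mathcal C_i$ and the walk from $r_i$ stays in $H_i$
forever with positive probability. Apply Lemma~\ref{l:surgery} with an arbitrary
admissible third half-tree.

In both cases the shift $W\mapsto W+u$ puts the two starting points in one cluster, and
it does not change the law of the walk on the events just described. Along a transient
path it changes the values of $\psi$ by a sequence that tends to zero, because
$u\in\ell^2(G)$. So in the shifted configuration the limit in \eqref{e:freq} equals $b_1$
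with positive probability from one starting point, and $b_2$ with positive probability
from the other. But almost surely this limit is constant on each cluster. This contradicts
\eqref{e:CM}, which applies since $\xi$ is independent of $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gauss}]
For a polynomial $p$ the field $p(L)W$ is a local factor. As $\phi$ is bounded and
continuous $\mu$-almost everywhere,
\[
\frac1n\,\E\sum_{x\in V_n}\big(f_n(x)-(p(L_n)W)(x)\big)^2\to\int(\phi-p)^2\,d\mu,
\]
and the right-hand side can be made arbitrarily small. The law of $f(o)$ has no atoms.
Hence, for any sequence $h_n\to h$, the level sets $\{f_n\ge h_n\}$ approximate
$\{f\ge h\}$. If $\eta(h)>0$, Lemma~\ref{l:gaussIS} and Theorem~\ref{t:crit} give the two
limits and the expander. If $\eta(h)=0$, the limits follow from \eqref{e:upper}.

To prove continuity, let $h^{(k)}\to h$. If $k(n)$ increases to infinity slowly enough and
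in unit steps, then at the levels $h_n=h^{(k(n))}$ we have $|\Cmax|/n-\eta(h_n)\to0$ in
probability. By the previous paragraph also $|\Cmax|/n\to\eta(h)$. Therefore
$\eta(h^{(k)})\to\eta(h)$.

It remains to see that $h_\star$ is finite. For $h>0$, the sum of $f$ over a given path of
$k$ vertices exceeds $hk$ with probability at most $\exp(-h^2k/(2\|\phi\|_\infty^2))$. A
union bound over paths gives $\eta(h)=0$ for large $h$. If all clusters are finite, mass
transport and the isoperimetric inequality on $G$ show that $o$ is incident to a closed
edge with probability at least $c$. This fails for very negative $h$.
\end{proof}

\begin{remark}
\textup{(i)} The proof of the two limits uses only that $[h,\infty)$ has non-empty interior
and a boundary of Lebesgue measure zero; one then takes rational $a$ in the surgery. They
hold in the same way for the sets $\{|f_n|\ge h\}$ and $\{|f_n|\le h\}$, $h>0$, which are not
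monotone in the field.

\textup{(ii)} In case (b), the correlation $r$ of $f$ at neighbouring vertices is at least
$-2\sqrt{d-1}/d$. Given $f(o)\ge0$, the expected number of neighbours with $f\ge0$ is
$d(1-\pi^{-1}\arccos r)$, which exceeds two when $d\ge8$. Then $\eta(0)>0$ by mass transport.
So for $d\ge8$ a random wave in any fixed window within the spectrum of $\Td$ has exactly two
nodal domains of linear size, on every sequence of tree-like $d$-regular expanders.
\end{remark}

Several questions remain. The argument is qualitative: it gives no rates and says nothing about
the critical window. It does not cover individual eigenvectors as in \cite{ES}, which are not
local in our sense. It also needs nonamenable clusters, and so has no bearing on the continuity
of the transition on $\mathbb Z^d$.

\end{document}
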